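\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}

\begin{document}

\title{Subvarieties of $\cA_g$ and isogeny classes in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

We show that in characteristic $p$ a subvariety of the moduli space of abelian varieties cannot avoid an isogeny class that is far enough from being ordinary. Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. For an abelian variety $A$ with Newton slopes $s_1,\dots,s_{2g}$ put
$$m(A)=\sum_{i=1}^{2g}\min(s_i,1-s_i).$$
This integer is additive on products. It is $0$ exactly when $A$ is ordinary, and $g$ exactly when $A$ is supersingular. A point of $\cA_g$ is indecomposable if it is not a product of two principally polarized abelian varieties of positive dimension.

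\begin{theo}
Let $X\subset\cA_g$ be any closed subvariety of codimension $c$. Every abelian variety $A$ of dimension $g$ over $k$ with $m(A)>c$ is isogenous to a point of $X$. If moreover $A$ is not supersingular, then it is isogenous to infinitely many indecomposable points of $X$.
\end{theo}

The problem of deciding which isogeny classes meet a given subvariety comes from the question whether every abelian variety is isogenous to a Jacobian \cite{CO}. Over $\overline{\mathbb Q}$ every proper subvariety misses some isogeny class \cite{CO,T,MZ}. Shankar and Tsimerman \cite[\S 2.2]{ST} conjectured the opposite behavior over $\Fp$. If a subvariety meets a Newton stratum in a set that is large enough and has large monodromy, then it should contain infinitely many points of each isogeny class in that stratum.

They proved \cite[\S 2.3]{ST} that an abelian fourfold over $\Fp$ of $p$-rank at most 2 is isogenous to the Jacobian of a stable curve. The reason is that its isogeny class contains a complete curve, which has to meet an ample divisor. Their argument gives the first assertion of theorem 1.1 for $c=1$. We know of no earlier result for arbitrary subvarieties of higher codimension, where there is no ampleness to appeal to. Theorem 1.1 proves the conclusion of their conjecture, in every dimension and codimension, for all non-supersingular Newton strata with $m>c$. It needs no hypothesis on $X$ or on $k$.

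In what follows $\cA_g$ is treated as a smooth stack, and subvarieties are closed and irreducible. We fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Cohomology has coefficients in this field, and Tate twists are omitted.

The first assertion of theorem 1.1 reduces to a single Newton polygon, as follows. An isogeny $\phi:(A,\theta)\to(B,\theta')$ of principally polarized abelian varieties has \emph{multiplier} $n$ if $\phi^*\theta'=n\theta$. Points joined by such an isogeny, for some $n$, are said to be in the same \emph{polarized isogeny class}. For a closed subset $D\subset\cA_g$ let $D[N]$ be the set of points admitting an isogeny of multiplier at most $N$ to a point of $D$. An isogeny of multiplier $n$ is determined by its kernel, a maximal isotropic subgroup scheme of $A[n]$. So the space of these isogenies is proper over $\cA_g$. Hence $D[N]$ is closed, and its formation commutes with base change.

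Let $\nu_m$ be the Newton polygon in which the slope $1/2$ occurs $2m$ times and all other slopes are $0$ or $1$. The Newton polygon of $A$ has height $m(A)/2$ at its midpoint, and to the left of the midpoint its slopes lie in $[0,1/2]$. So $m(A)\ge m$ if and only if this polygon lies on or above $\nu_m$. The set where $m(A)>c$ is therefore a closed Newton stratum. By a theorem of Oort \cite{O1}, each of its generic points has Newton polygon $\nu_{c+1}$. In section 2 we prove the following statement over any algebraically closed field of characteristic $p$.

\smallskip
\noindent $(*)$ \emph{A subvariety of codimension $c<g$ meets the polarized isogeny class of every point with Newton polygon $\nu_{c+1}$.}
\smallskip

\noindent Applying it to the finitely many geometric generic points of the stratum, we find an $N$ such that
\begin{equation}\label{bounded}
\{x\in\cA_g : m(A_x)>c\}\subset X[N].
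\end{equation}
This gives the first assertion of theorem 1.1, since every abelian variety over $k$ is isogenous to a principally polarized one.

To prove $(*)$ we show that some linear combination of Hecke translates of $X$ is a nonzero polynomial in the Chern classes of the Hodge bundle $\EE$. We then detect this polynomial on a complete family lying inside one isogeny class. For a vector bundle $L$ let $t_r(L)$ be the sum of the $r$th powers of its Chern roots. Let $\Gamma_c$ be the part of degree $c$ of $\mathbb C[t_1,t_3,t_5,\dots]$, where $t_r$ has degree $r$. The families we need are supplied by the next theorem.

\begin{theo}
Suppose that $x\in\cA_g(k)$ has Newton polygon $\nu_{c+1}$ and that $P\in\Gamma_c$ is nonzero. Then there is a smooth projective variety $Y$ and a morphism $f:Y\to\cA_g$, taking $Y(k)$ into the polarized isogeny class of $x$, such that $f^*P(\EE)\ne0$ in $H^{2c}(Y)$.
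\end{theo}

The supersingular case of theorem 1.1 reads:

\begin{theo}
Every subvariety of $\cA_g$ of codimension less than $g$ contains a supersingular point.
\end{theo}

The closure of the locus of Jacobians has codimension 1 in $\cA_4$ and codimension 3 in $\cA_5$, and its indecomposable points are the Jacobians of smooth curves. So we also obtain:

\begin{theo}
Every abelian fivefold $A$ over $k$ with $m(A)=4$ is isogenous to the Jacobians of infinitely many smooth curves. The same is true of every non-supersingular abelian fourfold of $p$-rank at most $2$.
\end{theo}

Each of the hypotheses of theorem 1.1 plays a role.

The inequality $m(A)>c$ cannot be weakened to $m(A)\ge c$ for any $c\ge1$. Indeed, if $g=c$ and $E$ is an ordinary elliptic curve, then $\{E\}\times\cA_{g-1}$ has codimension $c$ and contains no supersingular point. In particular theorem 1.3 is sharp. For any $g\ge c$ the locus of $p$-rank at most $g-c$ has codimension $c$ and misses every isogeny class with polygon $\nu_{c-1}$. So the bound is within 1 of the best possible for every $g$ and $c$.

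The second assertion fails for supersingular $A$. A general surface in $\cA_2$ meets the supersingular locus in a finite set, and in example 3.3 all the supersingular points of $X$ are decomposable.

We do not prove the whole of the conjecture of Shankar and Tsimerman. An isogeny class with $m\le1$ contains no complete curve, so our method says nothing about it. In particular we do not know whether every ordinary abelian fourfold over $\Fp$ is isogenous to a Jacobian.

\smallskip
\noindent
{\bf Related work:}
The use of complete families inside an isogeny class, that is, of Oort's isogeny leaves \cite{O2}, is due in this problem to Shankar and Tsimerman. Our families are built from quotients by copies of $\alpha_p$, as in Moret-Bailly \cite{MB} and Li and Oort \cite{LO}. Lagrangian Grassmannians of such quotients appear in Harashita \cite{H}. Averaging the Hecke translates of a cycle to get an invariant class is a known technique over $\mathbb C$; see Venkataramana \cite{V}.

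\section{Chern classes of families of isogenous abelian varieties}

In this section we prove theorem 1.2, then two lemmas about Hecke translates, and finally theorem 1.1.

For a vector bundle $L$ on a $k$-scheme let $\alpha(L)$ be the kernel of Frobenius on the vector group $L$. The functor $\alpha$ is an exact equivalence between vector bundles and finite locally free commutative group schemes killed by Frobenius $F$ and Verschiebung $V$. Its inverse is the Lie algebra, and it takes dual bundles to Cartier duals (see \cite[\S 2]{LO}). If $A\to B$ is an isogeny of abelian schemes with kernel $\alpha(L)$, then in $K$-theory
\begin{equation}\label{hodge}
[\EE_B]-[\EE_A]=[L^{\vee(p)}]-[L^\vee],
\end{equation}
where ${}^{(p)}$ denotes pullback by Frobenius. This is because the map $\EE_B\to\EE_A$ and the zero map $L^{\vee(p)}\to L^\vee$ both compute the co-Lie complex of the kernel.

We identify $t_r$ with the $r$th power sum symmetric function. Then $\Gamma_c$ has a basis consisting of the Schur $Q$-functions $Q_\mu$, where $\mu$ runs over the partitions of $c$ into distinct parts \cite[III.8]{M}. If $\mu$ has $j$ parts, then $Q_\mu$ vanishes in fewer than $j$ variables. In exactly $j$ variables its defining formula gives
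\begin{equation}\label{schur}
Q_\mu(z_1,\dots,z_j)=s_{\mu-\rho}(z_1,\dots,z_j)\prod_{a\le b}(z_a+z_b),
\end{equation}
where $\rho=(j,j-1,\dots,1)$ and $s_{\mu-\rho}$ is a Schur polynomial.

\smallskip
{\bf Proof of theorem 1.2.}
We may assume $c\ge1$. Put $m=c+1$. Let $P'$ be obtained from $P$ by the substitution $t_r\mapsto2(p^r-1)t_r$, and write $P'=\sum a_\mu Q_\mu$. As $P'\ne0$, we can define $j$ to be the smallest number of parts of a partition $\mu$ with $a_\mu\ne0$. Put $e=c-j(j+1)/2$. Then $e\ge0$, and
\begin{equation}\label{room}
m-2j-e=(j-1)(j-2)/2\ge0 .
\end{equation}
The variety $Y$ will depend only on $x$ and $j$.

We begin by choosing a good point in the isogeny class. The $p$-divisible group of $x$ is the orthogonal sum of an ordinary part and a supersingular part of dimension $m$. Polarizations on a supersingular isocrystal correspond to hermitian forms over the quaternion division algebra over $\mathbb Q_p$, and these are determined by their rank. So the polarized isogeny class of $x$ contains a point $(A_0,\theta_0)$ whose supersingular part is the $p$-divisible group of a product of $m$ supersingular elliptic curves.

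The covariant Dieudonn\'e module $M$ of this part satisfies $FM=VM$. It is self-dual for an alternating form with $\langle Fu,v\rangle=\langle u,Vv\rangle^\sigma$. The kernel of Frobenius on this part is a subgroup $\alpha(H)\subset A_0$, where $H$ is a vector space of dimension $m$. Up to a Frobenius twist, which does not affect what follows, we can identify $H$ with $F^{-1}M/M$. Define
$$h(u,v)=p\langle u,Fv\rangle \bmod p\qquad(u,v\in H).$$
This is linear in $u$ and $p$-linear in $v$. It is nondegenerate because the dual of the lattice $F^{-1}M$ is $VM=FM$.

Let $U$ be the tautological subbundle on the Grassmannian $G$ of $j$-planes in $H$, and let $z_1,\dots,z_j$ be the Chern roots of $U^\vee$. The form $h$ gives a section of $U^\vee\otimes U^{\vee(p)}$. Let $Z\subset G$ be its zero scheme. At a point of $Z$ the derivative of this section in the direction $\xi:U\to H/U$ is $(u,v)\mapsto h(\xi u,v)$. Since $h$ is nondegenerate the derivative is surjective. So $Z$ is smooth of codimension $j^2$, with class
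\begin{equation}\label{classZ}
[Z]=\prod_{a,b=1}^j(z_a+pz_b).
\end{equation}
We will see below that this class is nonzero, so $Z$ is not empty.

Over $Z$ let $A'$ be the dual of the abelian scheme $A_0/\alpha(U)$. Identifying $A_0$ with its dual, we get an isogeny $A'\to A_0$ with kernel $\alpha(U^\vee)$. Let $\theta'$ be the pullback of $\theta_0$ to $A'$. Its kernel is an extension
$$0\to\alpha(U^\vee)\to\ker\theta'\to\alpha(U)\to0.$$
At a closed point of $Z$ let $M_1\subset F^{-1}M$ be the inverse image of $U$. The Dieudonn\'e module of $\ker\theta'$ is $M_1/M_1^\vee$. The vanishing of $h$ on $U$ says that $\langle M_1,FM_1\rangle$ is integral, and then so is $\langle M_1,VM_1\rangle$. Hence $F$ and $V$ kill every closed fiber of $\ker\theta'$. Since $Z$ is reduced, they kill $\ker\theta'$ itself. So $\ker\theta'=\alpha(R)$ for a vector bundle $R$, and there is an exact sequence
$$0\to U^\vee\to R\to U\to0.$$
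The commutator pairing of $\theta'$ gives a nondegenerate bilinear form on $R$. It is alternating, also when $p=2$, because on each closed fiber it corresponds to the form $p\langle\ ,\ \rangle$ on $M_1/M_1^\vee$.

Let $\pi:Y\to Z$ be the bundle of Lagrangian subspaces of $R$, with tautological subbundle $S$. The polarization $\theta'$ descends to a principal polarization of $B=A'/\alpha(S)$. This defines $f:Y\to\cA_g$, and all closed fibers of $B$ are in the polarized isogeny class of $x$. We apply (\ref{hodge}) to the two isogenies $A'\to B$ and $A'\to A_0$. Frobenius pullback multiplies Chern roots by $p$, so for odd $r$ we find
\begin{equation}\label{power}
t_r(\EE_B)=(p^r-1)\bigl(t_r(S^\vee)+t_r(U^\vee)\bigr).
\end{equation}
Thus $P(\EE_B)$ is obtained from $P'$ by replacing each $t_r$ with $\frac12(t_r(S^\vee)+t_r(U^\vee))$.

Next we push this class down to $Z$. The Chern roots of $R$ are $\pm z_1,\dots,\pm z_j$. For a symmetric polynomial $\Phi$ in the Chern roots of $S^\vee$, the localization formula \cite{EG} for the Lagrangian Grassmannian gives
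$$\pi_*\Phi=\sum_{\epsilon\in\{\pm1\}^j}
\frac{\Phi(\epsilon_1z_1,\dots,\epsilon_jz_j)}{\prod_{a\le b}(\epsilon_az_a+\epsilon_bz_b)},$$
where the right side is to be simplified to a polynomial in the $z_a$. For odd $r$ we have
$$\frac12\sum_a\bigl((\epsilon_az_a)^r+z_a^r\bigr)=\sum_{\epsilon_a=1}z_a^r.$$
So for the class $P(\EE_B)$ the numerator of the term $\epsilon$ is $P'$ evaluated on those variables $z_a$ with $\epsilon_a=1$. By the choice of $j$ this is zero unless every $\epsilon_a$ is $1$. Using (\ref{schur}) we get
\begin{equation}\label{push}
\pi_*P(\EE_B)=\sum_{\mu\text{ with }j\text{ parts}}a_\mu\, s_{\mu-\rho}(z_1,\dots,z_j).
\end{equation}
The right side is a nonzero symmetric polynomial of degree $e$.

It remains to see that no such polynomial vanishes in the cohomology of $Z$. It is enough to show that the classes $s_\kappa(z)\cdot[Z]$ are linearly independent in the cohomology of $G$, where $\kappa$ runs over the partitions of $e$ with at most $j$ parts. The Chow ring of $G$ is a free abelian group, with a basis given by the Schur polynomials of partitions with at most $j$ parts, each at most $m-j$. By (\ref{classZ}),
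$$s_\kappa(z)\cdot[Z]\equiv s_\kappa(z)\,(z_1\cdots z_j)^j=s_{\kappa+(j,\dots,j)}(z)\pmod p .$$
By (\ref{room}) we have $\kappa_1+j\le e+j\le m-j$, so the classes on the right are distinct elements of the basis. The classes on the left are therefore independent modulo $p$, and hence independent over any field of characteristic $0$. So $P(\EE_B)\ne0$. If $Y$ is disconnected we replace it by a component on which this class is nonzero. Theorem 1.2 follows.

\smallskip
Let $\mathcal I$ be the moduli stack of isogenies of multiplier $\ell$. Its two projections $q_1,q_2$ to $\cA_g$ are finite and \'etale, of the same degree $\delta$. The normalized Hecke operator $T=\delta^{-1}q_{1*}q_2^*$ acts compatibly on cycles and on cohomology.

\begin{lemma}
Let $X\subset\cA_g$ be a subvariety of codimension $c<g$. Then some linear combination of the classes $T^i[X]$, $i\ge0$, is equal in $H^{2c}(\cA_g)$ to $P(\EE)$ for a nonzero $P\in\Gamma_c$.
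\end{lemma}

{\bf Proof.}
Choose $n\ge3$ prime to $p$. Over $\mathbb Z[1/n,\zeta_n]$ the moduli space with level $n$ structure has a smooth toroidal compactification whose boundary is a relative normal crossing divisor \cite{FC}. So we may identify the cohomology of $\cA_g$ with that of the complex moduli space, compatibly with $T$ and with the Chern classes of $\EE$.

At level $n$ the class $[X]$ extends to the toroidal compactification. By smooth and proper base change the same is true of the corresponding class over $\mathbb C$. By the decomposition theorem \cite{BBD} this class therefore comes from the intersection cohomology of the Satake compactification. By the theorem of Looijenga \cite{L} and Saper and Stern \cite{SS}, that intersection cohomology is the $L^2$ cohomology. Averaging over $Sp_{2g}(\mathbb Z/n\mathbb Z)$, we see that $[X]$ is represented by an element of the finite dimensional space $\mathcal H$ of square integrable harmonic $2c$-forms on $\cA_g(\mathbb C)$.

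The operator $T$ is self-adjoint on $\mathcal H$. So there is a polynomial $\Pi$ with $\Pi(1)=1$ such that $\Pi(T)$ is the projection of $\mathcal H$ onto the forms fixed by $T$. If $T\omega=\omega$ then
$$\|q_1^*\omega-q_2^*\omega\|^2=2\delta\bigl(\|\omega\|^2-\langle T\omega,\omega\rangle\bigr)=0.$$
The lift of such an $\omega$ to the Siegel upper half space is thus invariant under $\tau\mapsto\ell\tau$ as well as under $Sp_{2g}(\mathbb Z)$. It is then invariant under translation by symmetric matrices with entries in $\mathbb Z[1/\ell]$, and by continuity under all real translations. Together with $\tau\mapsto-\tau^{-1}$ these generate $Sp_{2g}(\mathbb R)$. The forms invariant under $Sp_{2g}(\mathbb R)$ are the polynomials in the Chern forms of $\EE$, and the even power sums of $\EE$ vanish. Hence $\Pi(T)[X]=P(\EE)$ for some $P\in\Gamma_c$.

To see that $P\ne0$ we return to characteristic $p$. Let $d=\dim X$. Define the degree of a $d$-cycle on $\cA_g$ to be the degree of its closure in the Satake compactification $\cA_g^*$, with respect to the ample class $\lambda=c_1(\EE)$. The boundary of $\cA_g^*$ has codimension $g>c$, so it has dimension less than $d$. Therefore $H_{2d}(\cA_g^*)$ injects into the Borel-Moore homology of $\cA_g$, and the degree of a cycle depends only on its class in $H^{2c}(\cA_g)$.

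The maps $q_1$ and $q_2$ extend to finite maps of Satake compactifications, with $q_1^*\lambda=q_2^*\lambda$. So $T$ preserves degrees. The cycle $\Pi(T)[X]$ therefore has degree $\deg X>0$, and its class is not zero. Lemma 2.1 follows.

\begin{lemma}
Let $x\in\cA_g(k)$ be a point that is not supersingular, and let $D$ be the union of the decomposable locus and a finite subset of $\cA_g(k)$. Then for every $N$ the $\ell$-adic Hecke orbit of $x$ contains a point outside $D[N]$.
\end{lemma}

{\bf Proof.}
Suppose that the orbit lies in $D[N]$. We first reduce to $k=\Fp$. Spread $x$ and the finite set out over a finitely generated $\Fp$-subalgebra of $k$, and choose a closed point $s$ at which $x$ is not supersingular. The set $D[N]$ spreads out to a closed set with fiber $D_s[N]$ at $s$. The $\ell$-adic Hecke correspondences are finite and \'etale, so each point of the orbit of $x_s$ is a specialization of a point of the orbit of $x$. Hence the orbit of $x_s$ lies in $D_s[N]$.

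Now let $k=\Fp$. Chai \cite[Proposition 4.1]{C} proved that the Zariski closure of the $\ell$-adic Hecke orbit of a non-supersingular point has $\ell$-adic monodromy group Zariski dense in $Sp_{2g}$. So the abelian variety at a geometric generic point of this closure is simple, and is not isogenous to one defined over $k$. But this point lies in the closed set $D[N]$, all of whose geometric points are isogenous either to a product or to an abelian variety defined over $k$. This contradiction gives lemma 2.2.

\smallskip
{\bf Proof of theorem 1.1.}
We first prove $(*)$. Suppose that $x$ has Newton polygon $\nu_{c+1}$ and that $X$ misses its polarized isogeny class. Then the support of each cycle $T^i[X]$ misses this class too. Take $P$ as in lemma 2.1, and take $f:Y\to\cA_g$ as in theorem 1.2 for this $P$. The image of $f$ is disjoint from all these supports, so $f^*T^i[X]=0$ for every $i$. Hence $f^*P(\EE)=0$, which is a contradiction. This proves $(*)$. As explained in the introduction, (\ref{bounded}) and the first assertion of the theorem follow.

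For the second assertion choose $x\in\cA_g(k)$ isogenous to $A$. Suppose that only finitely many indecomposable points of $X$ are isogenous to $A$, and let $D$ be the union of these points and the decomposable locus. By (\ref{bounded}) every point of the $\ell$-adic Hecke orbit of $x$ has an isogeny of multiplier at most $N$ to a point of $X$. That point of $X$ is isogenous to $A$, so it lies in $D$. Thus the whole orbit lies in $D[N]$, contrary to lemma 2.2. This completes the proof of theorem 1.1.

\section{Some examples}

We describe the families of section 2 for small $c$, and write out what the theorems say about Jacobians. Let $Y_j$ denote the family constructed from isotropic $j$-planes.

\smallskip
{\bf Example 3.1.}
If $c=1$ then $j=1$ and $Z$ consists of $p+1$ points. The components of $Y_1$ are Moret-Bailly pencils, on which $\lambda$ has degree $p-1$ by (\ref{push}).

If $c=3$ there are two families, both of dimension 3. The variety $Y_1$ is a $\mathbb P^1$-bundle over the Fermat surface of degree $p+1$. The variety $Y_2$ is a disjoint union of quadrics, one for each line on that surface. Put $\lambda_i=c_i(\EE)$ and consider
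$$P=3\lambda_1\lambda_2-2\lambda_3=\tfrac76t_1^3-\tfrac23t_3 .$$
By Faber \cite{F} this is proportional to the tautological part of the class of the Jacobian locus in $\cA_5$. From $Q_3=\frac43t_1^3+\frac23t_3$ and $Q_{21}=\frac43(t_1^3-t_3)$ we find
$$P'=2(p-1)(p-2)(2p-1)\,Q_3+(p-1)(3p^2-4p+3)\,Q_{21}.$$
So $P$ has degree $2(p^2-1)(p-2)(2p-1)$ on $Y_1$, and $Y_1$ detects it when $p$ is odd. For $p=2$ this degree is zero, and the proof uses $Y_2$ instead.

\smallskip
{\bf Example 3.2.}
There are three Newton polygons of fivefolds with $m=4$. With exponents denoting multiplicities, their slopes are
$$\bigl(0,(\tfrac12)^8,1\bigr),\qquad
\bigl((\tfrac13)^3,(\tfrac12)^4,(\tfrac23)^3\bigr),\qquad
\bigl((\tfrac25)^5,(\tfrac35)^5\bigr).$$
By theorem 1.4 every isogeny class with one of these polygons contains infinitely many Jacobians of smooth curves, for every $p$. For instance let $E$ be a supersingular elliptic curve and let $E'$ be any ordinary one, whose $j$-invariant may be transcendental. Then infinitely many smooth curves of genus 5 have Jacobian isogenous to $E'\times E^4$.

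The same remark applies in any dimension. If $X\subset\cA_g$ has codimension $c<g$ and $A'$ is any abelian variety of dimension $g-c-1$, then $A'\times E^{c+1}$ is isogenous to a point of $X$.

\smallskip
{\bf Example 3.3.}
Let $X$ be the closure of the locus of hyperelliptic Jacobians in $\cA_3$, which has codimension 1. By theorem 1.1 every non-supersingular abelian threefold of $p$-rank at most 1 is isogenous to the Jacobians of infinitely many smooth hyperelliptic curves. In characteristic 2 there is no smooth supersingular hyperelliptic curve of genus 3 \cite{SZ}. So in that characteristic all the supersingular points of $X$ are decomposable.

\end{document}
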